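# The parameterized complexity of conjunctive regular path queries: a complete classification

Claude

*Autonomous unpublished manuscript*

## Abstract

Romero, Barceló and Vardi, and later Figueira and Morvan, asked whether bounded semantic tree-width characterizes the classes of conjunctive regular path queries with fixed-parameter tractable evaluation. We show that it does not, and we find the correct criterion. Assuming FPT ≠ W[1], a recursively enumerable class of unions of conjunctive two-way regular path queries is fixed-parameter tractable if and only if it has bounded *semantic submodular width*, a measure introduced here. As part of the proof, we show that constraint satisfaction is W[1]-hard on every recursively enumerable class of hypergraphs of unbounded submodular width. Marx's lower bound for these classes assumed the Exponential Time Hypothesis.

## 1. Introduction

Unions of conjunctive two-way regular path queries (UC2RPQs) are the standard model of graph query languages. For a class $\mathcal C$ of queries, $\mathrm{Eval}(\mathcal C)$ asks whether a given database $G$ satisfies a given $\Gamma\in\mathcal C$. The parameter is $|\Gamma|$. We determine when this problem is fixed-parameter tractable (FPT).

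### Previous results

For recursively enumerable (r.e.) classes of conjunctive queries of bounded arity, Grohe [Gro] showed that the criterion is bounded *semantic tree-width*, assuming FPT ≠ W[1]. This is the least tree-width of an equivalent query.

For UC2RPQs, bounded semantic tree-width is sufficient [BRV, RBV], with improved running times in [FM, FGM]. Whether it is necessary was asked in [RBV, §IV] and [FM, §10.2], and is listed as open in [Mor]. The best partial result, by Figueira and Morvan [FM], proves necessity for *finitely-redundant* queries, whose expansions contain no infinite chain of strictly weaker and weaker queries. They also ask whether evaluation in para-NL, that is, in nondeterministic space $f(|\Gamma|)+O(\log|G|)$, implies bounded semantic path-width.

For a class $\mathcal H$ of hypergraphs, let $\mathrm{CSP}(\mathcal H)$ be the constraint satisfaction problem on instances whose hypergraph is in $\mathcal H$. Relations are given as lists of tuples, and the parameter is the hypergraph. Marx [Mar] proved that it is FPT when $\mathcal H$ has bounded submodular width. He proved the converse for r.e. classes under the Exponential Time Hypothesis (ETH), and the extension to query classes in [CGLP] inherits this assumption. Refutations of ETH were announced in October 2026; see [Mol] for an account. Nothing below depends on the status of ETH.

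### New results

Section 2 defines the semantic submodular width $\mathrm{ssw}(\Gamma)$. We work with Boolean queries and treat free variables in Section 6.

**Theorem 1 (classification).** *Let $\mathcal C$ be a class of Boolean UC2RPQs.*

1. *If $\mathrm{ssw}\le w$ on $\mathcal C$ for an integer $w\geq 1$, then $\mathrm{Eval}(\mathcal C)$ is solvable in time $f(|\Gamma|)\,|G|^{O(w)}$ with $f$ computable.*
2. *If $\mathcal C$ is r.e. and $\mathrm{ssw}$ is unbounded on $\mathcal C$, then $\mathrm{Eval}(\mathcal C)$ is W[1]-hard.*

*Moreover, $\mathrm{ssw}$ is computable up to a factor of $8$.*

**Theorem 2 (hardness for submodular width).** *If $\mathcal H$ is an r.e. class of hypergraphs of unbounded submodular width, then $\mathrm{CSP}(\mathcal H)$ is W[1]-hard.*

So Marx's characterization holds under FPT ≠ W[1]. We know of no earlier proof of this.

**Theorem 3 (tree-width is not the criterion).** *There is a decidable class $\{\gamma_k:k\ge3\}$ of Boolean one-way conjunctive regular path queries over a two-letter alphabet such that every UC2RPQ equivalent to $\gamma_k$ has tree-width at least $k$, while evaluation is in polynomial time and also in para-NL.*

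Theorem 3 answers both questions above negatively and unconditionally.

### Outline

Mutual reachability is an equivalence relation, and one database vertex determines its class in many such relations at once. A vertex can therefore act as a tuple of unbounded arity. This is the source of Theorem 3 and the reason submodular width appears.

The main obstacle to a lower bound is that a path query need not have a weakest expansion to serve as a core. In place of cores we use the hypergraphs *forced* by a query (Section 3). The CSP of a forced hypergraph reduces to evaluating the query. Section 4 shows that a query forcing only hypergraphs of small width can be rewritten to have small width. Section 5 proves Theorem 2, Section 6 proves Theorem 1, and Section 7 proves Theorem 3.

## 2. Definitions and tools

### Queries

A *database* is a finite directed multigraph with edges labelled by letters. Homomorphisms map vertices to vertices and edges to edges, preserving ends and labels. Traversing an $a$-edge backwards reads the letter $a^-$.

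A Boolean *C2RPQ* is an existentially quantified nonempty conjunction of atoms $x\xrightarrow{L}y$. Such an atom asks for a walk from $x$ to $y$ reading a word of the regular language $L$. A *UC2RPQ* is a finite union of C2RPQs. These queries are preserved by homomorphisms.

An *expansion* of a C2RPQ replaces each atom $x\xrightarrow{L}y$ by a fresh path reading a word of $L$, identifying $x$ and $y$ if the word is empty. An expansion of a union is an expansion of a disjunct. We have $G\models\Gamma$ exactly when some expansion of $\Gamma$ maps homomorphically to $G$. Expansions of a query of tree-width $t$ have tree-width at most $\max(2,t)$.

For a finite automaton $A$, let $G\times A$ be the usual product digraph on pairs (vertex, state). A *port query* over $A$ is a nonempty finite conjunction of atoms
$$(x,p)\rightsquigarrow(y,q),$$
where $x,y$ are variables and $p,q$ are states. The pairs occurring in atoms are its *ports*. A *match* in $G$ is a map $m$ from variables to vertices such that, for every atom, $(m(y),q)$ is reachable from $(m(x),p)$ in $G\times A$. We write $m(x,p)=(m(x),p)$.

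Every port query is a C2RPQ. Conversely, every UC2RPQ has an equivalent *standard form* as a union of port queries. To obtain it, let $A$ be the disjoint union of one automaton per atom, and branch over the choices of initial and final states.

### Hypergraphs

Our hypergraphs are finite and nonempty, with no empty hyperedges and no isolated vertices. A function $b:2^{V(H)}\to\mathbb R_{\ge0}$ is *admissible* for $H$ if it is monotone and submodular, $b(\emptyset)=0$, and $b(e)\le1$ for every hyperedge $e$.

The *submodular width* $\mathrm{subw}(H)$ is the least $w$ such that, for each admissible $b$, some tree decomposition of $H$ has $b(S)\le w$ for every bag $S$. It is at least $1$, and it can be computed by solving finitely many linear programs.

A *path* in $H$ is a nonempty sequence of distinct vertices in which consecutive vertices share a hyperedge. When we concatenate paths, we tacitly shorten the result to a path with the same ends.

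A *fractional $(X,Y)$-separator* is a nonnegative weighting of the hyperedges such that the hyperedges met by any $X$–$Y$ path have total weight at least $1$. A *fractional independent set* is a nonnegative vertex weighting $\mu$ with $\mu(e)\le1$ for all hyperedges $e$. A set $W$ is *$(\mu,\lambda)$-connected* if, for all disjoint $X,Y\subseteq W$, every fractional $(X,Y)$-separator has weight at least $\lambda\min(\mu(X),\mu(Y))$.

We use the following published results.

* **(M1)** [Mar, Theorem 4.1]. A CSP instance $I$ whose hypergraph $H$ has $\mathrm{subw}(H)\le w$ can be solved in time $f(H)\|I\|^{O(w)}$, with $f$ computable.
* **(M2)** [Mar, Theorem 5.1]. There is a constant $\lambda\in(0,1]$ such that, whenever $\mathrm{subw}(H)>\frac32(t+1)$, there are a fractional independent set $\mu$ and a $(\mu,\lambda)$-connected set $W$ with $\mu(W)\ge t$.
* **(GM)** [GM]. CSP is solvable in polynomial time on hypergraphs of bounded fractional edge cover number.
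* **(C)** [CE]. Given $t$ and a monadic second-order (MSO) sentence with quantification over vertex sets and edge sets, it is decidable whether the sentence holds in all databases of tree-width at most $t$.
* **(E)** [CGLV]. Equivalence of UC2RPQs is decidable.

### Semantic submodular width

The atoms of a port query $\delta$ form a digraph on its ports. Call the strongly connected components of this digraph *classes*, and write $[s]$ for the class of a port $s$. The hypergraph $H(\delta)$ has the classes as vertices and two kinds of hyperedges:

* for each variable $x$, the set $e_x$ of classes containing a port $(x,p)$;
* for each atom $s\rightsquigarrow s'$, the set $\{[s],[s']\}$.

**Definition.** $\mathrm{ssw}(\Gamma)$ is the infimum of $\max_{\delta\in\Delta}\mathrm{subw}(H(\delta))$ over all finite unions $\Delta$ of port queries, over arbitrary automata, that are equivalent to $\Gamma$. Empty maxima and suprema are $0$.

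This is at most the semantic tree-width plus one. Indeed, replacing each bag $S$ of a tree decomposition of $\delta$ by $\bigcup_{x\in S}e_x$ gives a tree decomposition of $H(\delta)$.

**Lemma 4.** *Deciding $G\models\delta$ reduces in polynomial time to a CSP instance with hypergraph $H(\delta)$.*

*Proof.* The values are the strongly connected components of $G\times A$. The constraint on $e_x$ asks for a vertex $v$ such that $(v,p)$ lies in the value of $[(x,p)]$ for every port $(x,p)$. It has at most $|V(G)|$ tuples. The constraint for $s\rightsquigarrow s'$ says that the value of $[s]$ reaches the value of $[s']$.

A match sends each class into a single component, and so gives a solution. Conversely, the vertices witnessing the constraints on the sets $e_x$ form a match. ∎

## 3. Forced hypergraphs

The *cells* of a database $D$ are its vertices and edges. Its *incidence graph* joins each edge to its ends. Connectedness of a set of cells refers to this graph. Homomorphisms map connected sets to connected sets.

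An *$H$-labelling* $\beta$ of $D$ assigns to each cell a subset, possibly empty, of some hyperedge of $H$. It is *full* if there are connected sets of cells $B_u$, for $u\in V(H)$, such that
$$u\in\beta(c)\ \text{ for all }c\in B_u,\qquad\text{and}\qquad \bigcap_{u\in e}B_u\ne\emptyset\ \text{ for all }e\in E(H).$$
The same definition applies to any graph with labelled nodes.

A homomorphism $h:D'\to D$ pulls $\beta$ back to $\beta\circ h$. Taking images of the sets $B_u$ shows:

(1) If $\beta\circ h$ is full, then $\beta$ is full.

**Definition.** $\Gamma$ *forces* $H$ if there are a database $D\models\Gamma$ and an $H$-labelling $\beta$ of $D$ such that $\beta\circ h$ is full for every homomorphism $h:D'\to D$ with $D'\models\Gamma$. We call $(D,\beta)$ a *witness*, and put
$$\mathrm{fw}(\Gamma)=\sup\{\mathrm{subw}(H):\Gamma\text{ forces }H\}.$$

The next reduction is in the style of Grohe's. Asimi, Barto and Dalmau [ABD] use a related sufficient condition for hardness, formulated for grids.

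**Lemma 5.** *Given a witness $(D,\beta)$ that $\Gamma$ forces $H$, and a CSP instance $I$ with hypergraph $H$, one can compute in polynomial time a database $D_I$ such that $D_I\models\Gamma$ if and only if $I$ is satisfiable.*

*Proof.* We may assume that $I$ has one relation $R_e$ per hyperedge. For a cell $c$, let $F(c)$ consist of the assignments on $\beta(c)$ that, for every $e$, agree on $\beta(c)\cap e$ with some tuple of $R_e$. Since $\beta(c)$ lies in a hyperedge, $|F(c)|\le\|I\|$.

The vertices of $D_I$ are the pairs $(v,\sigma)$ with $v\in V(D)$ and $\sigma\in F(v)$. Let $c$ be an $a$-edge from $v$ to $v'$. For all $\sigma\in F(v)$, $\tau\in F(c)$ and $\sigma'\in F(v')$ such that $\tau$ agrees with $\sigma$ and with $\sigma'$ on common variables, add an $a$-edge from $(v,\sigma)$ to $(v',\sigma')$, carrying $\tau$. Thus every cell of $D_I$ carries an assignment, and adjacent cells agree. There is a projection homomorphism $D_I\to D$.

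A solution of $I$ gives a homomorphism $D\to D_I$ by restriction, so $D_I\models\Gamma$.

Conversely, if $D_I\models\Gamma$, the pull-back of $\beta$ is full. All cells of the connected set $B_u$ give $u$ the same value. For each $e$, a cell of $\bigcap_{u\in e}B_u$ shows that these values satisfy $R_e$. ∎

**Lemma 6.** *It is decidable whether $(D,\beta)$ is a witness that $\Gamma$ forces $H$.*

*Proof.* First check $D\models\Gamma$. Every model of $\Gamma$ receives a homomorphism from an expansion. By (1), it therefore suffices to test the databases $D'$ of tree-width at most $\max(2,|\Gamma|)$.

A homomorphism to the fixed database $D$ is described by a partition of the cells. Satisfaction of $\Gamma$ and fullness are MSO-definable. Apply (C) to the sentence "if $\Gamma$ holds, then every homomorphism to $D$ gives a full pull-back". ∎

## 4. Forced hypergraphs determine the semantic width

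Let $\gamma,\delta$ be port queries over $A$. Call $\delta$ a *specialization* of $\gamma$ if there is a map $m$ from the variables of $\gamma$ to those of $\delta$ such that, for every atom $s\rightsquigarrow s'$ of $\gamma$, the atoms of $\delta$ contain a directed path from $m(s)$ to $m(s')$. Then $\delta$ implies $\gamma$. This is a variant of the homomorphic images of refinements used in [FM].

**Theorem 7.** *Let $\Gamma$ be in standard form over $A$, with at most $n$ variables per disjunct. Every $G\models\Gamma$ satisfies a specialization $\delta$ of a disjunct of $\Gamma$ that has at most $2n$ variables and*
$$\mathrm{subw}(H(\delta))\le2\,\mathrm{fw}(\Gamma).$$

*Proof.* Let $\mathcal S$ be the set of strongly connected components of $G\times A$, and let $N=2^{|\mathcal S|}+1$.

**Step 1: a tower of models.** We construct homomorphisms
$$G=D_0\leftarrow D_1\leftarrow\dots\leftarrow D_N,$$
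where $D_1,\dots,D_N$ are expansions of $\Gamma$, with the following property.

(2) If $V(H)\subseteq\mathcal S$ and some $H$-labelling of $D_i$ has a full pull-back to $D_{i+1}$, then $\Gamma$ forces $H$.

Given $D_i$, list the finitely many pairs $(H,\beta)$ in which $V(H)\subseteq\mathcal S$, $\Gamma$ does not force $H$, and $\beta$ is an $H$-labelling of $D_i$. Process them in turn, maintaining a model $D'$ of $\Gamma$ with a homomorphism to $D_i$. Initially $D'=D_i$.

For the current pair, the pull-back of $\beta$ to $D'$ is not a witness. So some model $D''$ of $\Gamma$ has a homomorphism to $D'$ along which the pull-back is not full. Replace $D'$ by $D''$. By (1), a labelling that is not full stays so under all later pull-backs. At the end, let $D_{i+1}$ be an expansion mapping to $D'$. This proves (2).

**Step 2: a forced hypergraph.** Fix a match of a disjunct $\gamma$ in $D_N$, and a witnessing walk in $D_N\times A$ for each atom. The image of such a walk in $G\times A$ passes through a sequence of components, which we call its *itinerary*. A walk cannot re-enter a component, so each member of the itinerary occupies one interval of positions. Different atoms have disjoint itineraries, because they use disjoint parts of $A$. Let $U\subseteq\mathcal S$ be the union of the itineraries.

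For $u\in U$, let $B_u^N$ consist of

* the vertices of $D_N$ at the positions in the interval of $u$, and
* the edges traversed by steps that start or end in that interval.

This set is connected. The sets of two consecutive members of an itinerary share an edge.

Let $B_u^i$ be the image of $B^N_u$ in $D_i$, and define
$$\mathcal K_i=\Big\{\emptyset\neq S\subseteq U:\ \bigcap_{u\in S}B_u^i\ne\emptyset\Big\}.$$
We have $\mathcal K_N\subseteq\dots\subseteq\mathcal K_1$. By the choice of $N$, there is an $i$ with $1\le i<N$ and $\mathcal K_i=\mathcal K_{i+1}$.

Write $D=D_i$ and $B_u=B_u^i$, and put $\beta(c)=\{u:c\in B_u\}$. Let $H$ be the hypergraph on $U$ whose hyperedges are the nonempty sets $\beta(c)$. Each hyperedge belongs to $\mathcal K_{i+1}$, so the sets $B_u^{i+1}$ show that the pull-back of $\beta$ to $D_{i+1}$ is full. By (2), $\Gamma$ forces $H$.

**Step 3: the specialization.** Let $Z\subseteq V(D)$ consist of the vertices of the expansion $D$ that come from query variables, together with the images of the variables of $\gamma$ under our match. Then $|Z|\le2n$. Deleting $Z$ from the incidence graph leaves pieces of paths, each with at most two neighbours in $Z$.

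Project the walks to $D\times A$. A *visit* is a position $(z,p)$ with $z\in Z$. Its *colour* is the component containing its image in $G\times A$. Let $\delta$ have an atom $s\rightsquigarrow s'$ whenever

* $s,s'$ are consecutive visits of one walk, or
* $s,s'$ are visits of the same colour, including the case $s=s'$.

The variables of $\delta$ lie in $Z$, and the map $D\to G$ gives a match of $\delta$. Each walk starts and ends with a visit, so $\delta$ is a specialization of $\gamma$.

Ports of the same colour are in the same class by construction. Ports in the same class have the same colour, because $D\to G$ gives a match. So we may identify $V(H(\delta))$ with
$$U'=\{u\in U:B_u\cap Z\ne\emptyset\}.$$
Then $e_z=\beta(z)$ for every variable $z$ of $\delta$, and $\beta(z)=\emptyset$ for the other $z\in Z$. Every remaining hyperedge of $H(\delta)$ is a singleton, or a pair of members of one itinerary with no member of $U'$ between them.

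**Step 4: its width.** Every itinerary starts in $U'$. For $u\in U$, let $\varphi(u)$ be the last member of $U'$ at or before $u$ in its itinerary. We claim:

(a) every fibre of $\varphi$ is connected in $H$;

(b) every hyperedge of $H(\delta)$ lies in $\varphi(e)$ for some $e\in E(H)$;

(c) for every $e\in E(H)$, there are $z,z'\in Z$ with $\varphi(e)\subseteq\beta(z)\cup\beta(z')$.

Consecutive members of an itinerary lie in a common hyperedge, which gives (a).

Claim (b) is clear for singletons and for the sets $e_z$. For a pair $\{u,u'\}$ with $u$ first, take a hyperedge containing $u'$ and its immediate predecessor, which $\varphi$ sends to $u$.

For (c), write $e=\beta(c)$. If $c\in Z$, then $\varphi(e)=\beta(c)$. Otherwise let $z,z'$ be the neighbours of the piece containing $c$, and let $u\in e$. The union of the sets $B_{u''}$ with $\varphi(u'')=\varphi(u)$ is connected, contains $c$, and meets $Z$. So it contains $z$ or $z'$. Among these sets only $B_{\varphi(u)}$ meets $Z$. Hence $\varphi(u)\in\beta(z)\cup\beta(z')$.

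Now let $b$ be admissible for $H(\delta)$, and put $b'(S)=b(\varphi(S))/2$. This function is monotone. It is submodular because $\varphi(S\cup T)=\varphi(S)\cup\varphi(T)$ and $\varphi(S\cap T)\subseteq\varphi(S)\cap\varphi(T)$. By (c), it is admissible for $H$.

Take a tree decomposition of $H$ with $b'\le\mathrm{subw}(H)$ on all bags, and apply $\varphi$ to each bag. By (a) and (b), the result is a tree decomposition of $H(\delta)$. Its bags have $b$-value at most $2\,\mathrm{subw}(H)\le 2\,\mathrm{fw}(\Gamma)$. ∎

Up to renaming, there are finitely many port queries over $A$ with at most $2n$ variables. Let $\Gamma[t]$ be the union of those $\delta$ that specialize a disjunct of $\Gamma$ and have $\mathrm{subw}(H(\delta))\le t$. Theorem 7 gives
$$\Gamma\equiv\Gamma[t]\ \text{ whenever }t\ge2\,\mathrm{fw}(\Gamma),\qquad\text{and hence}\qquad \mathrm{ssw}(\Gamma)\le2\,\mathrm{fw}(\Gamma).\tag{3}$$

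**Proposition 8.** $\mathrm{fw}(\Gamma)\le4\,\mathrm{ssw}(\Gamma)$.

*Proof.* Let $(D,\beta)$ witness that $\Gamma$ forces $H$. Let $\Delta\equiv\Gamma$ be a union of port queries whose hypergraphs have submodular width at most $w$. Some $\delta\in\Delta$, over an automaton $A$, has a match $m$ in $D$, and so $w\ge1$. We show that $\mathrm{subw}(H)\le4w$.

For a class $K$ of $\delta$, let $U_K$ be the intersection of the sets $\beta(m(x))$ over the variables $x$ with a port in $K$. A *tour* at a port $s$ is a closed walk in $D\times A$, based at $m(s)$, through the images of all ports of $[s]$. Tours exist, possibly of length zero.

Put $t=|E(H)|+1$. For each atom $s\rightsquigarrow s'$, choose a walk consisting of $t$ tours at $s$, then a walk from $m(s)$ to $m(s')$, then $t$ tours at $s'$. These walks define an expansion $\xi\to D$ of $\delta$. The pull-back of $\beta$ to $\xi$ is full.

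To keep the $2t+1$ parts of each walk disjoint, form a labelled graph $X$ as follows. Start with one node for each variable. Give each part its own path, called a *block*, listing the cells it passes through, including both end vertices. Link the blocks of each atom in order by extra edges, and link the first and last blocks to the atom's variables. Label all nodes using $\beta$. Contracting the extra edges gives the incidence graph of $\xi$, so $X$ is full. Fix witnessing sets $B_u$ and nodes $c_e\in\bigcap_{u\in e}B_u$.

Add one *hub* node for each class $K$, with label $U_K$. At each end of each atom, one of the $t$ tour blocks contains no $c_e$. Delete it and join its two neighbours to the hub of its class. Call the resulting graph $X'$.

The graph $X'$ is still full. A path in $B_u$ between surviving nodes either avoids a deleted block or traverses all of it. In the second case $u\in U_K$, so the path can use the hub instead. This gives connected sets $B'_u$ that retain the nodes $c_e$.

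Without its hubs, $X'$ is a forest. Each tree is either a subdivided star around a variable $x$, or the middle of an atom $s\rightsquigarrow s'$. Its neighbouring hubs lie in one hyperedge of $H(\delta)$, namely $e_x$ or $\{[s],[s']\}$.

Let $b$ be admissible for $H$. For a set $S$ of nodes of $X'$, let $\hat b(S)$ be the $b$-value of the union of their labels. This function is monotone and submodular, and is at most $1$ on single nodes. Also $\hat b(e_x)\le b(\beta(m(x)))\le1$. So $\hat b/2$ is admissible for $H(\delta)$, and $H(\delta)$ has a tree decomposition with $\hat b\le2w$ on all bags.

For each tree of the forest, take a decomposition with bags of size at most two, add the corresponding hyperedge to every bag, and attach it at a bag containing that hyperedge. We obtain a tree decomposition of $X'$ with $\hat b\le\max(2w,4)\le4w$ on all bags.

Finally, replace each bag $S$ by $\{u:B'_u\cap S\ne\emptyset\}$. This is a tree decomposition of $H$ with $b\le4w$ on all bags. ∎

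## 5. W[1]-hardness for unbounded submodular width

We route a large grid fractionally through $H$ with *constant* congestion, with each grid node placed at a single hyperedge.

Given nonnegative weights on paths, the *load* of a hyperedge is the total weight of the paths meeting it. A *routing* is a probability distribution on paths whose ordered pair of ends has law $\nu\times\nu$, for some distribution $\nu$ on $V(H)$. Let $\eta(H)$ be the minimum, over all routings, of the maximum load. The minimum exists by compactness and is positive.

**Lemma 9.** *Let $0<r\le1/2$ and $0<\lambda\le1$. Suppose $\mu$ is a fractional independent set and $W$ is $(\mu,\lambda)$-connected, with $\mu(W)>2/(\lambda r^2)$. Then $\eta(H)\le11r$.*

*Proof.* Let $\nu$ be $\mu$ restricted to $W$ and normalized. Applying connectedness to singletons shows that the support of $\nu$ lies in one component of $H$.

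Fix a probability distribution $\omega$ on $E(H)$. The *cost* of a path is the $\omega$-weight of the hyperedges it meets. Let $d(x,y)$ be the least cost of an $x$–$y$ path. Then $d$ is symmetric, satisfies the triangle inequality, and is at most $1$ on the support of $\nu$. By the minimax theorem, it suffices to prove
$$\mathbb E_{x,y\sim\nu}\,d(x,y)\le11r$$
for every $\omega$.

Put $\theta=1/(\lambda r\mu(W))$, so that $\theta<r/2\le1/4$. We have:

(4) If $X,Y$ are disjoint and every $X$–$Y$ path costs at least $r$, then $\min(\nu(X),\nu(Y))\le\theta$.

Indeed, $\omega/r$ is then a fractional $(X\cap W,Y\cap W)$-separator of weight $1/r$.

Call $v$ *heavy* if the one-vertex path $v$ costs at least $r$, and *light* otherwise. The heavy vertices have $\nu$-mass at most
$$\frac1r\sum_e\omega(e)\nu(e)\le\frac1{r\mu(W)}\le\theta.$$

Consider the components induced by the light vertices. Statement (4) applies to any division of these components into two groups. If each had mass at most $\theta$, some group would have mass in $(\theta,2\theta]$. The other group would then have mass at least $1-3\theta>\theta$, a contradiction. So some component $L$ has mass greater than $\theta$, and (4) gives $\nu(L)\ge1-2\theta\ge1/2$.

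Let $T\subseteq L$ be a maximal set with pairwise distances greater than $4r$. We claim that $|T|\le1/r$. Assume $|T|\ge2$. From each $x\in T$, follow a path inside $L$ towards another point of $T$, and stop as soon as the cost reaches $r$. The cost is then below $2r$, because all vertices on the path are light. Two such paths cannot meet a common hyperedge, since their starting points would be at distance less than $4r$. The claim follows.

The balls of radius $4r$ around the points of $T$ cover $L$. One of them, with centre $x$, therefore has mass at least $r/2>\theta$. Apply (4) to this ball and $Y=\{y:d(x,y)>5r\}$ to get $\nu(Y)\le\theta$. Any two points outside $Y$ are at distance at most $10r$. So the expected distance is at most $10r+2\theta\le11r$. ∎

The next lemma uses the *optimality* of a routing to find many hyperedges that each carry a constant fraction of the maximum load.

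**Lemma 10.** *Suppose $\eta(H)\le1/(8M)$. Then there are hyperedges $e_1,\dots,e_M$, a distribution $\nu$, and random paths $\Pi_1,\dots,\Pi_M$ such that $\Pi_j$ starts in $e_j$, its last vertex has law $\nu$, and*
$$\sum_{j=1}^M\Pr[\Pi_j\text{ meets }e]\le16\qquad\text{for every }e\in E(H).$$

*Proof.* Write $\eta=\eta(H)$. Let $f$ be an optimal routing, with end law $\nu\times\nu$, and put $g_1=f$. For $j=1,\dots,M$:

* let $e_j$ have maximum load under $g_j$, and call this load $a_j$;
* let $f_j$ be the restriction of $g_j$ to the paths meeting $e_j$;
* put $g_{j+1}=g_j-f_j$.

Since $a_j\le\eta$, each of $g_1,\dots,g_M$ has total weight at least $7/8$.

We claim that $a_j\ge\eta/8$. For $x,y$ in the support of $\nu$, let $\rho(x,y)\in[0,1]$ be the $g_j$-weight of the $x$–$y$ paths divided by $\nu(x)\nu(y)$. Put
$$X=\Big\{x:\sum_y\nu(y)\rho(x,y)\ge\tfrac34\Big\}.$$
Markov's inequality gives $\nu(X)\ge1/2$. Since $\rho\rho'\ge\rho+\rho'-1$ for $\rho,\rho'\in[0,1]$, all $x,x'\in X$ satisfy
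$$\sum_y\nu(y)\rho(x,y)\rho(x',y)\ge\tfrac12.$$

Build a new routing through a random intermediate vertex, as in Valiant's two-phase routing. Draw $x,x'$ independently from $\nu$ conditioned on $X$. Draw $y$ with probability proportional to $\nu(y)\rho(x,y)\rho(x',y)$. Draw an $x$–$y$ path and an $x'$–$y$ path proportionally to $g_j$, and join them at $y$.

Each of the two halves equals a given path $P$ with probability at most $4g_j(P)$. Conditioning on $X$ contributes a factor of at most $2$, and normalizing the choice of $y$ contributes another. So the new routing has maximum load at most $8a_j$. By the definition of $\eta$, this proves the claim.

It follows that
$$\sum_{j=1}^M f_j/a_j\le(8/\eta)f.\tag{5}$$

To generate $\Pi_j$, draw a path $P$ from the probability distribution $f_j/a_j$. Start at a vertex of $P\cap e_j$ and follow $P$ backwards to its first vertex $x$. Then follow a path drawn from $f$ conditioned on starting at $x$. The last vertex has law $\nu$.

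By (5), the first parts put total load at most $8$ on any hyperedge. Again by (5), the laws of the vertices $x$ sum to at most $(8/\eta)\nu$. So the laws of the second parts sum to at most $(8/\eta)f$, and they also contribute load at most $8$. ∎

**Proposition 11.** *There is an absolute constant $c$ with the following property. Given $k\ge2$, a hypergraph $H$ with $\mathrm{subw}(H)>ck^4$, and a simple $n$-vertex graph $F$, one can compute a CSP instance with hypergraph $H$ that is satisfiable if and only if $F$ has a $k$-clique. The time is $g(H,k)\,n^{O(1)}$, with $g$ computable.*

*Proof.* Put $M=k^2$ and $r=1/(88M)$. For large enough $c$, (M2) and Lemma 9 give $\eta(H)\le1/(8M)$. Apply Lemma 10, indexing its hyperedges by the nodes of the $k\times k$ grid.

For each grid edge $ab$, couple $\Pi_a$ and $\Pi_b$ so that they end at the same vertex, and join them. This gives a distribution $p_{ab}$ on $e_a$–$e_b$ paths. The grid has maximum degree at most $4$, so
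$$\sum_{ab}\ \sum_{P\text{ meets }e}p_{ab}(P)\le64\qquad\text{for all }e\in E(H).\tag{6}$$
For fixed hyperedges $e_a$, these requirements on the $p_{ab}$ form a rational linear system. We can therefore compute a solution from $H$ and $k$ by trying all choices of hyperedges.

Use the standard grid formulation of Clique. Each grid edge carries a vertex of $F$, written with $\ell=\lceil\log_2n\rceil$ bits. The condition at node $(i,j)$ is:

* its horizontal edges carry the same vertex $v$, and its vertical edges carry the same vertex $v'$;
* $v=v'$ if $i=j$, and $vv'\in E(F)$ if $i\ne j$.

These conditions can be met exactly when $F$ has a $k$-clique.

Distribute the $\ell$ bits of each grid edge $ab$ among the paths in the support of $p_{ab}$, giving $P$ at most $\ell\,p_{ab}(P)+1$ bits. Each vertex of $H$ *holds* the bits whose paths contain it. Its value in the CSP is an assignment to those bits.

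By (6), the vertices of a hyperedge $e$ together hold at most $64\ell+q$ distinct bits, where $q$ depends only on $H$ and $k$. The vertices of $e_a$ together hold all bits of the grid edges at $a$. Let $R_e$ consist of the tuples induced by those assignments to the bits held in $e$ that satisfy the conditions at all nodes $a$ with $e_a=e$. Then $|R_e|\le2^q(2n)^{64}$.

A solution of the grid problem gives a solution of the CSP. Conversely, in a CSP solution all copies of a bit agree, because consecutive vertices of its path share a hyperedge. The resulting bits satisfy all grid conditions. ∎

**Proof of Theorem 2.** Given $(F,k)$, enumerate $\mathcal H$ until a hypergraph with $\mathrm{subw}(H)>ck^4$ appears. This takes time depending computably on $k$ alone. Proposition 11 completes an fpt-reduction from Clique. ∎

## 6. Proof of Theorem 1

**Algorithm.** Suppose $\mathrm{ssw}(\Gamma)\le w$, and put $\Gamma$ in standard form. By Proposition 8 and (3), $\Gamma\equiv\Gamma[8w]$. This finite union is computable from $\Gamma$. Evaluate each disjunct using Lemma 4 and (M1).

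**Hardness.** If $\mathrm{ssw}$ is unbounded on $\mathcal C$, then so is $\mathrm{fw}$, by (3). Given $(F,k)$, enumerate the tuples $(\Gamma,H,D,\beta)$ with $\Gamma\in\mathcal C$. Stop when $\mathrm{subw}(H)>ck^4$ and $(D,\beta)$ witnesses that $\Gamma$ forces $H$. The test is decidable by Lemma 6. The search terminates and depends only on $k$. Proposition 11 followed by Lemma 5 now produces, in FPT time, a database that satisfies $\Gamma$ exactly when $F$ has a $k$-clique.

**Approximation.** As $t$ grows, $\Gamma[t]$ changes at finitely many computable values. Use (E) to find the least $t\geq0$ with $\Gamma\equiv\Gamma[t]$. Then
$$\mathrm{ssw}(\Gamma)\le t\le2\,\mathrm{fw}(\Gamma)\le8\,\mathrm{ssw}(\Gamma).\qquad∎$$

**Free variables.** Suppose $\Gamma$ has $d$ output variables, and the input includes a tuple $\bar u$ to be tested. Add new letters $\#_1,\dots,\#_d$, and say that a vertex has *mark $i$* if it has a $\#_i$-loop. Define a Boolean query $\Gamma^\circ$ by two requirements: every mark occurs, and after identifying vertices with a common mark, the tuple of marked vertices satisfies $\Gamma$.

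This is a UC2RPQ computable from $\Gamma$. A shortest witnessing walk in the quotient visits each pair (marked vertex, state) at most once. Each visit lifts to at most $d$ jumps between equally marked vertices. So $\Gamma^\circ$ is a finite union over the possible patterns of jumps.

Adding loops at $\bar u$ reduces evaluation of $\Gamma$ to evaluation of $\Gamma^\circ$. Checking that all marks occur and taking the quotient gives the converse reduction. Hence Theorem 1 classifies all r.e. classes of UC2RPQs, with $\mathrm{ssw}(\Gamma^\circ)$ as the measure.

## 7. Proof of Theorem 3

We adapt the example of Grohe and Marx [GM] that separates fractional edge covers from hypertree width.

For $k\ge3$, let $N=k^2(k+1)$, and let $\mathcal F$ be the family of subsets of $[N]$ of size $N-k$. Any two members intersect. A set meeting all members has at least $k+1$ elements.

Assign distinct codewords $0^t1$, with $1\le t\le N+|\mathcal F|$, to the elements $i\in[N]$ and the sets $S\in\mathcal F$. Call them $w_i$ and $w_S$, and define
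$$\gamma_k=\bigwedge_{i\in[N]}x_i\xrightarrow{w_i}x_i\ \wedge\ \bigwedge_{S\in\mathcal F}\ \bigwedge_{\substack{i,j\in S\\ i\ne j}}x_i\xrightarrow{(w_S)^*}x_j .$$

### Semantic tree-width

Let $D$ be the expansion of $\gamma_k$ in which each starred word is used once. Give *index* $i$ to $x_i$ and to the inner vertices of the paths starting at $x_i$. A directed walk that starts at some $x_i$ and reads a codeword must follow a path of $D$ labelled by that codeword.

Suppose $\gamma_k$ is equivalent to a UC2RPQ of tree-width $t$. Some expansion $\xi$ of that query has a homomorphism $h:\xi\to D$, and $\xi$ has a match $m$ of $\gamma_k$. The vertex $h(m(x_i))$ is entered by a $1$-edge, so it is some $x_j$. It also starts a walk reading $w_i$, so $j=i$.

Let $T_S\subseteq V(\xi)$ be the union of witnessing walks for the atoms labelled $(w_S)^*$. It is connected, contains $m(x_i)$ for all $i\in S$, and maps to vertices whose indices lie in $S$. The sets $T_S$ pairwise intersect.

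By the Helly property of subtrees, every tree decomposition of $\xi$ has a bag meeting all the $T_S$. The indices of the images of that bag meet every member of $\mathcal F$, so the bag has at least $k+1$ vertices. Thus $k\le\mathrm{tw}(\xi)\le\max(2,t)$, which gives $t\ge k$.

### Polynomial time

In a database $G$ with $n$ vertices, mutual reachability by walks in $(w_S)^*$ is an equivalence relation. Write $[v]_S$ for the class of $v$. Put $e_i=\{S\in\mathcal F:i\in S\}$ and
$$R_i=\big\{([v]_S)_{S\in e_i}:\ \text{a closed walk at }v\text{ reads }w_i\big\}.$$
Then $G\models\gamma_k$ if and only if some assignment $\sigma$ on $\mathcal F$ has $\sigma|_{e_i}\in R_i$ for all $i$.

This CSP is computable in polynomial time. Giving each $e_i$ weight $1/(N-k)$ yields a fractional edge cover of weight at most $2$. Apply (GM).

### Para-NL

Represent each tuple of $R_i$ by the least vertex producing it. Equality of classes and existence of the closed walks are in NL. Since NL is closed under complement (Immerman–Szelepcsényi), we may use these tests as subroutines. It remains to name a solution with $O(\log n)+f(k)$ bits, and to decode the name in the same space.

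Order $\mathcal F$. For $z\in R_j$ and $S\in e_j$, consider the tuples of $R_j$ that agree with $z$ on all coordinates before $S$. Let $p_S(z)$ be the fraction of them that also agree on $S$, and put $c_S(z)=\lceil\log_2(1/p_S(z))\rceil$. The product of the $p_S(z)$ is $1/|R_j|\geq 1/n$, so
$$\sum_{S\in e_j}c_S(z)\le L:=\lceil\log_2n\rceil+|\mathcal F|.$$
Call $z$ *$i$-cheap* if $\sum_{S\in e_j\setminus e_i}c_S(z)\le L/k$. This can be tested by counting, within the space bound. We need two facts.

* **Each $z$ fails to be $i$-cheap for fewer than $k^2$ values of $i$.** Every $S$ lies outside exactly $k$ of the sets $e_i$, so the sums for all $i$ add up to at most $kL$.
* **At most $2^{L/k}$ of the $i$-cheap tuples of $R_j$ have prescribed values on $e_j\cap e_i$.** Generate the coordinates in order, using the prescribed values on $e_j\cap e_i$. Draw each other coordinate from its conditional distribution in $R_j$ given the earlier ones, and stop if no tuple has the current prefix. Each tuple in question is generated with probability $\prod_{S\in e_j\setminus e_i}p_S(z)\ge2^{-L/k}$.

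Let $\sigma$ be a solution, and write $z_j=\sigma|_{e_j}$. By the first fact and the choice of $N$, there is an $i$ for which $z_1,\dots,z_{k+1}$ are all $i$-cheap. Name $\sigma$ by

* the index $i$ and the tuple $z_i$, and
* for each $j\le k+1$, the rank of $z_j$ among the $i$-cheap tuples of $R_j$ that agree with $z_i$.

By the second fact, the ranks take at most $(k+1)(L/k+1)$ bits. The whole name thus takes $O(\log n)+f(k)$ bits, with an absolute constant in the $O(\cdot)$.

The algorithm tries all names, skipping those with a rank out of range. Every $S\in\mathcal F$ contains some $j\le k+1$. Whenever $\sigma(S)$ is needed, the algorithm recomputes $z_j$ for the least such $j$ by scanning $R_j$, and reads off its $S$-coordinate. It accepts if, for every $i'\in[N]$, some tuple of $R_{i'}$ agrees with $\sigma$. Besides the name, this uses a constant number of pointers and counters and $f(k)$ further bits. ∎

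## 8. Remaining questions

We do not characterize the classes with para-NL evaluation; Theorem 3 shows only that semantic path-width is not the criterion. Our structure theorem uses the fact that an expansion has boundedly many branch vertices, so it does not cover queries with nested transitive closure. The exact complexity of deciding semantic tree-width, left open in [FM], is not addressed here.
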